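\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathscr A}
\newcommand{\cM}{\mathscr M}
\newcommand{\cP}{\mathscr P}
\newcommand{\bfa}{\mathbf a}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\den}{den}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Waring's problem for polynomials]{On Waring's problem for polynomials\\
in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_q(k)$ be the least $s$ for which every sum of $k$-th powers in $\F_q[t]$ of
sufficiently large degree is a strict sum of $s$ such powers. We prove that
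\[
G_q(k)\le 17k+5
\]
for every prime power $q$ and every $k\in\mathbb N$. For fixed $q$, the best bound
previously known for general $k$ had order $k\log k$. The new bound has the correct order
of magnitude whenever $k$ is coprime to $q$.
\end{abstract}
\maketitle

\section{Introduction}
Waring's problem for polynomials over a finite field $\F_q$, of characteristic $p$, goes
back to Paley \cite{Pal}. Leading terms may cancel in a representation
\begin{equation}\label{1.1}
N=x_1^k+\ldots+x_s^k\qquad (x_i\in\F_q[t]),
\end{equation}
so the problem resembles the classical one only when the degrees of the variables are
restricted. We follow the conventions of Liu and Wooley \cite{LW}. Let $P(N)$ be the least
integer $P$ such that $\deg N\le kP$ and the coefficient of $t^{kP}$ in $N$ is a sum of
$k$-th powers in $\F_q$. Thus $P(N)=\lceil(\deg N)/k\rceil$, unless the leading
coefficient of $N$ forces an increase by one. The representation \eqref{1.1} is {\it
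strict} when $\deg x_i\le P(N)$ for all $i$. We write $G_q(k)$ for the least $s$ such that
every sum of $k$-th powers of sufficiently large degree has a strict representation
\eqref{1.1}.

The circle method was first applied to this problem by Car \cite{Car}, Webb \cite{Web} and
Kubota \cite{Kub}, under the hypothesis $p>k$. Liu and Wooley \cite{LW} removed this
hypothesis by means of smooth polynomials, and showed that
\begin{equation}\label{1.2}
G_q(k)\le Ck\log k+O(k\log\log k),
\end{equation}
where $C=1$ when $p>k$, and $C\le 4/3$ in all cases. Sawin \cite{Saw} and Hase-Liu
\cite{HL} have since used geometric methods to obtain an asymptotic formula with a number
of variables linear in $k$, provided that the field is large in terms of $k$. Linear bounds
are also known for certain special exponents (see \cite{LW,Yam}). For a fixed field and
general $k$, however, the bound \eqref{1.2} has to our knowledge not been improved. We
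determine the order of magnitude of $G_q(k)$, uniformly in $q$.

\begin{theorem}\label{t1.1}
Let $q$ be a power of the prime $p$, and suppose that $p\nmid k$. Then
\[
k\le G_q(k)\le 17k+5.
\]
\end{theorem}

The Frobenius map shows that $G_q(pk)=G_q(k)$, so the upper bound holds for every $k$. We
have not optimised the constant $17$, and \eqref{1.2} remains numerically superior for
exponents of moderate size.

Theorem \ref{t1.1} follows from a lower bound of the expected order for the number of
representations. Call $N$ {\it eligible for $P$} when $\deg N\le kP$, the coefficient of
$t^{kP}$ in $N$ is a sum of $k$-th powers in $\F_q$, and $N$ is congruent to a sum of
$k$-th powers modulo each irreducible polynomial. These conditions are necessary for
\eqref{1.1} to have a solution with all $\deg x_i\le P$.

\begin{theorem}\label{t1.2}
Suppose that $k\ge2$, $p\nmid k$ and $s\ge 17k+5$, and let $P$ be sufficiently large in
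terms of $q$, $k$ and $s$. Then for every $N$ eligible for $P$, the equation \eqref{1.1}
has $\gg_{q,k,s}q^{(s-k)P}$ solutions with $\deg x_i\le P$ $(1\le i\le s)$.
\end{theorem}

The main step is a mean value estimate. Let $\cA_\ell(M)$ be the set of monic polynomials
of degree $M$ of the form $z\pi_1\cdots\pi_\ell$, where the $\pi_j$ are monic irreducibles
and
\[
\deg z<\deg\pi_1<\ldots<\deg\pi_\ell\le 2M/\ell .
\]
For fixed $\ell\ge2$ and large $M$ this set has $\gg q^M$ elements. With the standard
notation recalled in \S2, put
\begin{equation}\label{1.3}
\Phi(\alpha)=\sum_{x\in\cA_\ell(M)}e(\alpha x^k).
\end{equation}

\begin{theorem}\label{t1.3}
Suppose that $k\ge2$ and $p\nmid k$. Let $\varepsilon>0$, and let $\ell$ be sufficiently
large in terms of $k$ and $\varepsilon$. Then for each real $s\ge16k+1$ one has
\[
\int_\T|\Phi(\alpha)|^s\,d\alpha\ll q^{(s-k+\varepsilon)M}.
\]
\end{theorem}

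For comparison, over the integers the bound $G(k)\le\lceil k(\log k+4.20032)\rceil$ of
Br\"udern and Wooley \cite{BW} was recently replaced by $G(k)\ll k$ in work of Chow and
Dietmann \cite{CD}, and Davidson \cite{Dav} has carried their method over to number
fields. Stronger estimates over $\mathbb Z$ have been derived from the weak Bombieri--Lang
conjecture, a proof of which has been announced (see \cite{DW} and the account in
\cite{HY}). All of this work concerns characteristic zero.

The framework of our argument is taken from earlier work. When the variable in a Weyl sum
has a factor $m$, the substitution $\alpha\mapsto\alpha m^k$ leads to a shorter sum. This
underlies the iterative method of Vaughan \cite{Vau}. It is applied to sets of arcs in
\cite{BW}, and to sets of large values in \cite{CD}. In the latter setting, the loss at
each step is the number of large values lying on one fibre of the substitution.
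Orthogonality bounds this number, but the bound permits the same loss each time that the
degree of the variable is halved, and so a logarithm accumulates. Chow and Dietmann avoid
it by estimating short sums of $e(ax^k/g)$ for highly powerful moduli $g$. Their estimate
requires binomial coefficients $\binom kD$ with $D=O(\log k)$ to be units. In
characteristic $p$ this can fail completely: when $k\equiv1\pmod{p^h}$, one has
$\binom kD=0$ for $2\le D<p^h$.

We make no improvement in the bound for an individual fibre. We show instead that fibres
occurring at different lengths cannot be large simultaneously. Starting from one large
value, we alternately branch along a fibre and multiply by the $k$-th power of a random
polynomial. This generates a tree whose leaves supply large values of a single short sum.
If the leaves are nearly orthogonal, then the Hal\'asz--Montgomery method (see \cite{Mon})
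bounds the {\it product} of the sizes of the fibres by the quantity that previously bounded
each of them. The difficulty is that each branching depends on the multipliers already
chosen. We remove these adaptive perturbations one at a time by Cauchy's inequality, in
the spirit of the $q$-analogue of van der Corput's method \cite{GR,HB}, though with
multiplicative variables in place of shifts. Each application halves the saving, and this
is offset by doubling the degree of the next multiplier. The only information about the
distribution of $k$-th powers needed here is that a unit has few $k$-th roots modulo a
given polynomial.

Notation is fixed in \S2. In \S3 we stratify the set of large values according to the
sizes of its fibres. The estimates that yield near-orthogonality are proved in \S4, and in
\S5 we construct the tree and establish Theorem \ref{t1.3}. A minor arc estimate is
deduced in \S6. The circle method is applied in \S7 to prove Theorems \ref{t1.1} and
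\ref{t1.2}.

\section{Notation and preliminaries}
The case $k=1$ of Theorem \ref{t1.1} is trivial, so we suppose throughout that $k\ge2$ and
$p\nmid k$. The letters $\pi$ and $\varpi$ denote monic irreducible polynomials, divisors
are always monic, and $\omega(g)$ is the number of irreducible divisors of $g$. For
$\alpha=\sum a_it^i\in\F_q((1/t))$ we put $|\alpha|=q^{\deg\alpha}$, with
$\deg0=-\infty$, and
\[
\|\alpha\|=\Bigl|\sum_{i<0}a_it^i\Bigr|,\qquad e(\alpha)=\psi(a_{-1}),
\]
where $\psi$ is a fixed non-trivial additive character of $\F_q$. The compact group
$\T=\F_q((1/t))/\F_q[t]$ is identified with $\{\alpha:|\alpha|<1\}$. Its Haar probability
measure, denoted by $\mes$, is preserved under multiplication by any non-zero polynomial.

For monic $g$, let $\Gamma(g)=\{\gamma\in\T:g\gamma=0\}$, a group of order $|g|$. The {\it
denominator} $\den\gamma$ of a torsion element of $\T$ is the monic generator of its
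annihilator. For $x\in\F_q[t]$ and integers $m\ge0$, one has
\begin{equation}\label{2.1}
\sum_{\gamma\in\Gamma(g)}e(\gamma x)=|g|\,1_{g\mid x},\qquad
\int_{|\beta|<q^{-m}}e(\beta x)\,d\beta=q^{-m}\,1_{\deg x<m}.
\end{equation}

\begin{lemma}\label{l2.1}
Let $g$ be monic and $c\in\F_q[t]$. The number of monic $x$ of degree $\mu$ with $(x,g)=1$
and $x^k\equiv c\pmod g$ is at most $k^{\omega(g)}(q^\mu|g|^{-1}+1)$.
\end{lemma}

\begin{proof}
There are at most $k$ roots modulo each irreducible divisor of $g$. Since $p\nmid k$, a
non-zero root lifts uniquely to higher powers of that divisor. Hence $x$ lies in one of at
most $k^{\omega(g)}$ residue classes modulo $g$.
\end{proof}

In \S\S3--6 we work with an integer $\ell\ge2$, a real number $d$, and integers $d_j$
satisfying
\[
1\le d_1<d_2<\ldots<d_\ell\le d,\qquad n=d_1+\ldots+d_\ell .
\]
Let $\cP_j$ be the set of monic irreducibles of degree $d_j$. These sets are disjoint, and
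\begin{equation}\label{2.2}
q^{d_j}/(2d)\le\card\cP_j\le q^{d_j}.
\end{equation}
With $\pi_1,\ldots,\pi_\ell$ chosen independently and uniformly from
$\cP_1,\ldots,\cP_\ell$, define
\[
F_j(\alpha)=\E\,e\bigl(\alpha(\pi_1\cdots\pi_j)^k\bigr),\qquad F=F_\ell .
\]
Then $|F_j|\le1$, and
\begin{equation}\label{2.3}
F_j(\alpha)=\frac1{\card\cP_j}\sum_{\pi\in\cP_j}F_{j-1}(\alpha\pi^k).
\end{equation}
Implicit constants may depend on $q$, $k$, $\ell$, $s$ and $\varepsilon$. We write
$X\lesssim Y$ when $X\ll d^CY$ for some $C=C(k,\ell)$.

The sum \eqref{1.3} is composed of sums of this type, with $d=2M/\ell$. An element of
$\cA_\ell(M)$ determines its factors $z,\pi_1,\ldots,\pi_\ell$. Hence, on indicating the
dependence of $F$ on $\mathbf d=(d_1,\ldots,d_\ell)$, we have
\begin{equation}\label{2.4}
\Phi(\alpha)=\sum_{\mathbf d}\Bigl(\prod_{j=1}^\ell\card\cP_j\Bigr)
\sum_{\substack{z\text{ monic}\\ \deg z=M-n}}F_{\mathbf d}(\alpha z^k),
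\end{equation}
where $\mathbf d$ is subject to $0\le M-n<d_1<\ldots<d_\ell\le d$. There are at most
$M^\ell$ such tuples. For large $M$ there are also $\gg M^\ell$ of them, because these
inequalities define the dilate by $M$ of a polytope in $\mathbb R^\ell$ with non-empty
interior. By \eqref{2.2}, each tuple accounts for between $q^M(2M)^{-\ell}$ and $q^M$
elements of $\cA_\ell(M)$. In particular,
\begin{equation}\label{2.5}
\card\cA_\ell(M)\gg q^M.
\end{equation}

\section{A stratification of the set of large values}
Fix an index $j_0$ with $1\le j_0<\ell$, and a real number $b$ with $0<b\le n$. By
\eqref{2.3}, a large value of $F$ gives rise to large values of $F_{j_0}$. We classify the
ways in which this can happen.

A {\it profile} is a tuple consisting of a number $\lambda$ and pairs $(R_j,J_j)$ for
$j_0<j\le\ell$, in which all entries are integral powers of $2$ and
\[
\tfrac14q^{-b}\le\lambda\le1,\qquad 1\le R_j\le\card\cP_j,\qquad 1\le J_j\le q^{kd_j}.
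\]
The number of profiles is $\lesssim1$. So is the number $H$ of powers of $2$ in the
interval $[1,q^{kd}]$. For a given profile, put
\[
\rho_j=R_j/\card\cP_j,\qquad \rho=\prod_{j_0<j\le\ell}\rho_j .
\]

We attach to the profile a sequence of subsets of $\T$, beginning with
\[
S_{j_0}=\{\beta\in\T:|F_{j_0}(\beta)|\ge\lambda\}.
\]
Suppose that $S_{j-1}$ has been defined. Call $\pi\in\cP_j$ {\it good for $\beta$} when
$\beta\pi^k\in S_{j-1}$. Let $S_j^*$ be the set of $\beta$ for which at least $R_j$
elements of $\cP_j$ are good, and put
\[
c_j(\beta,\pi)=\card\{\gamma\in\Gamma(\pi^k):\beta+\gamma\in S_j^*\}.
\]
Then $S_j$ is the set of $\beta\in S_j^*$ for which there are at least $R_j/H$ good
$\pi\in\cP_j$ with
\begin{equation}\label{3.1}
J_j\le c_j(\beta,\pi)<2J_j .
\end{equation}
All of these sets are finite unions of balls.

\begin{lemma}\label{l3.1}
Every $\alpha$ with $|F(\alpha)|\ge q^{-b}$ lies in the set $S_\ell$ attached to some
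profile satisfying
\begin{equation}\label{3.2}
\lambda\rho\gtrsim q^{-b}.
\end{equation}
\end{lemma}

\begin{proof}
The set $S_j$ depends only on $\lambda$ and the pairs of index at most $j$. Summing over
all choices of these entries, we claim that
\begin{equation}\label{3.3}
|F_j(\beta)|\le\tfrac12q^{-b}+2^{j-j_0+1}\sum\lambda\rho_{j_0+1}\cdots\rho_j\,
1_{S_j}(\beta)\qquad(j_0\le j\le\ell).
\end{equation}
When $j=j_0$ and $|F_{j_0}(\beta)|>\frac12q^{-b}$, this follows on choosing $\lambda$ with
$\lambda\le|F_{j_0}(\beta)|<2\lambda$.

For the inductive step, fix $\beta$ and the entries that determine $S_{j-1}$. If some
element of $\cP_j$ is good for $\beta$, choose $R_j$ so that the number of good elements
lies in $[R_j,2R_j)$. Then $\beta\in S_j^*$, whence $1\le c_j(\beta,\pi)\le q^{kd_j}$ for
every $\pi$. By the box principle, there is a choice of $J_j$ for which $\beta\in S_j$. In
all cases, therefore,
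\[
\frac1{\card\cP_j}\sum_{\pi\in\cP_j}1_{S_{j-1}}(\beta\pi^k)\le
2\sum_{R_j,J_j}\rho_j1_{S_j}(\beta),
\]
and \eqref{3.3} follows from \eqref{2.3}. The lemma is a consequence of the case $j=\ell$,
since the sum has $\lesssim1$ terms.
\end{proof}

\begin{lemma}\label{l3.2}
For every profile one has
\[
\mes S_\ell\lesssim\rho^{-1}\prod_{j_0<j\le\ell}J_jq^{-kd_j}.
\]
\end{lemma}

\begin{proof}
For $\pi\in\cP_j$, let $U_\pi$ be the set of $\beta\in S_j^*$ for which $\pi$ is good and
\eqref{3.1} holds. Both $\beta\pi^k$ and $c_j(\beta,\pi)$ are constant on cosets of
$\Gamma(\pi^k)$, and so
\[
\sum_{\gamma\in\Gamma(\pi^k)}1_{U_\pi}(\beta+\gamma)\le2J_j1_{S_{j-1}}(\beta\pi^k).
\]
Integration gives $\mes U_\pi\le2J_jq^{-kd_j}\mes S_{j-1}$. Each point of $S_j$ lies in at
least $R_j/H$ of the sets $U_\pi$. Hence
\[
\mes S_j\le2H\rho_j^{-1}J_jq^{-kd_j}\mes S_{j-1}.
\]
We iterate this inequality and use the trivial bound $\mes S_{j_0}\le1$.
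\end{proof}

\section{Weyl sums with adaptive perturbations}
It remains to bound the product of the numbers $J_j$. The estimates needed for this are
independent of the stratification, and we prove them in the following setting.

Let $B>0$ and $1\le r\le\ell$. Let $g_1,\ldots,g_r$ be pairwise coprime monic polynomials
whose product is the $k$-th power of a product of at most $\ell$ distinct irreducibles.
Let $m_0,\ldots,m_r$ be independent random monic polynomials, always coprime to
$g_1\cdots g_r$. We suppose that $m_i$ has degree $\mu_i$ and takes no value with
probability exceeding $(4d)^\ell q^{-\mu_i}$, and that
\begin{equation}\label{4.1}
\deg g_i\le2^{i+1}B\quad(1\le i\le r),\qquad \mu_i\ge2^{i+3}B\quad(0\le i<r).
\end{equation}
The polynomial $g_1\cdots g_r$ has at most $(k+1)^\ell$ divisors $w$. For each of them,
and every $c$, Lemma \ref{l2.1} gives
\begin{equation}\label{4.2}
\Prob\bigl(m_i^k\equiv c\ (\mathrm{mod}\ w)\bigr)\lesssim|w|^{-1}+q^{-\mu_i}.
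\end{equation}

Put $\varphi_h(\delta)=\E\,e(\delta m_h^k)$. For $0\le h<i\le r$, define non-negative
functions $\Psi_{h,i}$ on $\T$ by $\Psi_{h,h+1}=|\varphi_h|^2$ and
\begin{equation}\label{4.3}
\Psi_{h,i}(\delta)=\E\max_{\gamma\in\Gamma(g_{i-1})}
\Psi_{h,i-1}(\delta m_{i-1}^k+\gamma)\qquad(i\ge h+2).
\end{equation}
The maximum lies inside the expectation, so the perturbation $\gamma$ may depend on the
multiplier that precedes it.

\begin{lemma}\label{l4.1}
Let $2\le i\le r$. Suppose that $\delta\in\T$ has denominator $w$, where
$w\mid g_i\cdots g_r$ and $\deg w\le\mu_{i-1}$. Then for $0\le h\le i-2$ one has
\[
\Psi_{h,i}(\delta)\lesssim q^{-2^{h+2}B}+|w|^{-2^{h+2-i}}.
\]
\end{lemma}

\begin{proof}
Let $m_h'$ be an independent copy of $m_h$, and for $\Delta\in\F_q[t]$ put
\[
\nu_h(\Delta)=|g_{h+1}|\,1_{g_{h+1}\mid\Delta}\,\Prob\bigl(m_h^k-(m_h')^k=\Delta\bigr).
\]
By \eqref{2.1}, for every $\theta\in\T$ we have
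\begin{equation}\label{4.4}
\max_{\gamma\in\Gamma(g_{h+1})}|\varphi_h(\theta+\gamma)|^2\le
\sum_{\gamma\in\Gamma(g_{h+1})}|\varphi_h(\theta+\gamma)|^2
=\sum_\Delta\nu_h(\Delta)e(\theta\Delta).
\end{equation}
A divisor $u$ of $w$ is coprime to $g_{h+1}$, because $h+1<i$. It therefore follows from
\eqref{4.2}, with modulus $ug_{h+1}$, and from \eqref{4.1} that
\begin{equation}\label{4.5}
\sum_{\Delta:\,u\mid\Delta}\nu_h(\Delta)\lesssim|u|^{-1}+|g_{h+1}|q^{-\mu_h}
\le|u|^{-1}+q^{-2^{h+2}B}.
\end{equation}

We fix $i$ and use downward induction on $h$, treating all permitted $\delta$ at once.
When $h=i-2$, the relations \eqref{4.3} and \eqref{4.4} give
\[
\Psi_{h,i}(\delta)\le\E\,V(m_{i-1}^k),\qquad\text{where}\qquad
V(z)=\sum_\Delta\nu_h(\Delta)e(\delta z\Delta).
\]
The function $V$ has period $w$, and by \eqref{4.4} it is non-negative. Since
$\deg w\le\mu_{i-1}$, we deduce from \eqref{4.2} that
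\[
\Psi_{h,i}(\delta)\lesssim|w|^{-1}\sum_{z\bmod w}V(z)
=\sum_{\Delta:\,w\mid\Delta}\nu_h(\Delta).
\]
The case $h=i-2$ now follows from \eqref{4.5}.

Suppose next that $h<i-2$. We claim that for $h+2\le j\le i$ and all $\theta\in\T$,
\begin{equation}\label{4.6}
\Psi_{h,j}(\theta)\le\sum_\Delta\nu_h(\Delta)\Psi_{h+1,j}(\theta\Delta)^{1/2}.
\end{equation}
When $j=h+2$, the left hand side is at most
$\sum_\Delta\nu_h(\Delta)\varphi_{h+1}(\theta\Delta)$ by \eqref{4.4}, and the claim
follows from the triangle inequality. If it holds for $j-1$, then
\[
\Psi_{h,j}(\theta)\le\sum_\Delta\nu_h(\Delta)\,\E\max_{\gamma\in\Gamma(g_{j-1})}
\Psi_{h+1,j-1}(\theta\Delta m_{j-1}^k+\gamma\Delta)^{1/2}.
\]
Here $\gamma\Delta\in\Gamma(g_{j-1})$, so Cauchy's inequality bounds the expectation by
$\Psi_{h+1,j}(\theta\Delta)^{1/2}$. This proves \eqref{4.6}.

We apply \eqref{4.6} with $j=i$ and $\theta=\delta$, and sort the terms according to
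$u=(\Delta,w)$. The denominator of $\delta\Delta$ is $w/u$. By \eqref{4.5} and the
inductive hypothesis,
\[
\Psi_{h,i}(\delta)\lesssim\sum_{u\mid w}\bigl(|u|^{-1}+q^{-2^{h+2}B}\bigr)
\bigl(q^{-2^{h+2}B}+|w/u|^{-2^{h+2-i}}\bigr).
\]
There are $O(1)$ terms, and $|u|^{-1}|w/u|^{-\eta}\le|w|^{-\eta}$ whenever $0<\eta\le1$.
This completes the induction.
\end{proof}

The denominator in Lemma \ref{l4.1} must be large for the bound to be useful, yet no
larger than the next multiplier. A stopping time locates a stage at which both
requirements are met.

\begin{lemma}\label{l4.2}
For $1\le i\le r$, let $\gamma_i\in\Gamma(g_i)$ be any function of $m_i,\ldots,m_r$. Put
$\delta_{r+1}=0$ and $\delta_i=\delta_{i+1}m_i^k+\gamma_i$. Then
\[
\E\bigl(|\varphi_0(\delta_1)|^2\,1_{\deg\den\delta_1>8B}\bigr)\lesssim q^{-4B}.
\]
\end{lemma}

\begin{proof}
Write $w_i=\den\delta_i$. Then $w_i\mid g_iw_{i+1}$, so that $w_i\mid g_i\cdots g_r$ and
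\begin{equation}\label{4.7}
\deg w_i\le\deg w_{i+1}+2^{i+1}B.
\end{equation}
For $2\le i\le r$, let $\Omega_i$ be the event that $i$ is the largest index with
$\deg w_i>2^iB$. If $\deg w_1>8B$, then $\deg w_2>4B$ by \eqref{4.7}, so one of these
events occurs. On $\Omega_i$ we have $\deg w_{i+1}\le2^{i+1}B$, and hence
\begin{equation}\label{4.8}
2^iB<\deg w_i\le2^{i+2}B\le\mu_{i-1}.
\end{equation}

Both $\Omega_i$ and $\delta_i$ are determined by $m_i,\ldots,m_r$. By independence and
\eqref{4.3}, an induction on $i$ shows that
\[
\E\bigl(|\varphi_0(\delta_1)|^2\bigm|m_i,\ldots,m_r\bigr)\le\Psi_{0,i}(\delta_i).
\]
On $\Omega_i$ the right hand side is $\lesssim q^{-4B}$, by Lemma \ref{l4.1} and
\eqref{4.8}. We sum over $i$ to complete the proof.
\end{proof}

Small denominators are handled by orthogonality and M\"obius inversion, as in the treatment
of the Gram matrix in \cite[\S3]{CD}.

\begin{lemma}\label{l4.3}
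Let $\mathscr B$ be a subset of a coset of $\Gamma(g_1\cdots g_r)$, let $\lambda>0$, and
let $X$ be the number of $\beta\in\mathscr B$ with $|\varphi_0(\beta)|\ge\lambda$. Then
$\lambda^2X\lesssim1+\Xi^{1/2}$, where
\[
\Xi=\sum_{\substack{\beta,\beta'\in\mathscr B\\ \deg\den(\beta-\beta')>8B}}
|\varphi_0(\beta-\beta')|^2 .
\]
\end{lemma}

\begin{proof}
In this proof $\beta$ and $\beta'$ run over the $X$ points in question. Choose $c_\beta$
of modulus $1$ with $c_\beta\varphi_0(\beta)\ge\lambda$. Cauchy's inequality gives
\begin{equation}\label{4.9}
\lambda^2X^2\le\E\Bigl|\sum_\beta c_\beta e(\beta m_0^k)\Bigr|^2
=\sum_{\beta,\beta'}c_\beta\overline{c_{\beta'}}\varphi_0(\beta-\beta').
\end{equation}
The pairs with $\deg\den(\beta-\beta')>8B$ contribute at most $X\Xi^{1/2}$ in absolute
value.

When $w\mid g_1\cdots g_r$ and $\deg w\le8B$, let $T(w)$ be the contribution to
\eqref{4.9} of the pairs with $\beta-\beta'\in\Gamma(w)$. Partition the points into
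classes modulo $\Gamma(w)$, and choose a point $\beta_C$ in each class $C$. Since
$\deg w\le\mu_0$, it follows from \eqref{4.2} and orthogonality that
\begin{align*}
0\le T(w)&=\sum_C\E\Bigl|\sum_{\beta\in C}c_\beta e\bigl((\beta-\beta_C)m_0^k\bigr)
\Bigr|^2\\
&\lesssim\sum_C|w|^{-1}\sum_{z\bmod w}\Bigl|\sum_{\beta\in C}c_\beta
e\bigl((\beta-\beta_C)z\bigr)\Bigr|^2=X.
\end{align*}
By M\"obius inversion, the contribution of the pairs with $\den(\beta-\beta')=w$ is a sum
of $O(1)$ terms $\pm T(u)$ with $u\mid w$. There are $O(1)$ choices of $w$. Hence
$\lambda^2X^2\lesssim X+X\Xi^{1/2}$, and the lemma follows.
\end{proof}

\section{Large value and mean value estimates}
We now combine the work of the last two sections. Write
\[
E=5k^2d\log_2\ell .
\]

\begin{theorem}\label{t5.1}
Uniformly for $b>0$, one has
\[
\mes\{\alpha\in\T:|F(\alpha)|\ge q^{-b}\}\ll q^{(16k+1)b+E-kn}.
\]
\end{theorem}

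\begin{proof}
Since $n\le\ell d$, we may suppose that $d$ is large in terms of $q$, $k$ and $\ell$. Put
$B=b+d$. Working upwards from the index $1$, partition $\{1,\ldots,\ell\}$ into non-empty
blocks $I_0,\ldots,I_r$ of consecutive indices, in such a way that the sums
$\mu_i=\sum_{j\in I_i}d_j$ satisfy
\begin{equation}\label{5.1}
\mu_i<2^{i+3}B+d\quad(0\le i\le r),\qquad\mu_i\ge2^{i+3}B\quad(0\le i<r).
\end{equation}
If $r=0$, then $n<8b+9d$ and the asserted bound is trivial. We therefore suppose that
$r\ge1$. Then $b\le n$, and since $2^{r+2}d\le\mu_{r-1}\le\ell d$, we have
$r\le\log_2\ell-2$.

Apply the construction of \S3 with $j_0=\max I_0$. By Lemma \ref{l3.1}, it suffices to
bound $\mes S_\ell$ for a single profile satisfying \eqref{3.2}. We may suppose that
$S_\ell$ is non-empty, and we fix $\alpha\in S_\ell$.

\smallskip
{\it The choice of fibres.} Write $J_j=q^{\kappa_j}$, so that $0\le\kappa_j\le kd_j$. For
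$1\le i\le r$, let $I_i'$ be the set of $j\in I_i$ with $R_j\ge2$, and put
\[
K_i=\sum_{j\in I_i'}\kappa_j,\qquad D=\sum_{\substack{j_0<j\le\ell\\ R_j=1}}d_j .
\]
Arrange $I_i'$ in non-increasing order of $\kappa_j/d_j$, and let $A_i$ be the longest
initial segment, possibly empty, for which
\begin{equation}\label{5.2}
k\sum_{j\in A_i}d_j\le2^{i+1}B.
\end{equation}
If $A_i\ne I_i'$, then adjoining the next index produces an initial segment whose total
degree exceeds $2^{i+1}B/k$, and hence exceeds $(\mu_i-d)/(4k)$. As $K_i\le k\mu_i$, this
implies that
\[
kd+\sum_{j\in A_i}\kappa_j\ge\frac{\mu_i-d}{4k\mu_i}K_i\ge\frac{K_i}{4k}-\frac d4 .
\]
In all cases, then, one has $K_i\le4k\sum_{j\in A_i}\kappa_j+5k^2d$. Put
$A=A_1\cup\ldots\cup A_r$ and $J=\prod_{j\in A}J_j$. Summing over $i$, we obtain
\begin{equation}\label{5.3}
\prod_{j_0<j\le\ell}J_j\le J^{4k}q^{kD+5k^2dr}.
\end{equation}
We shall prove that
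\begin{equation}\label{5.4}
J\lesssim q^{2b-D}.
\end{equation}

\smallskip
{\it The tree.} For each $j\in A$, $\varpi\in\cP_j$ and $\beta\in\T$, fix distinct
elements
\[
\xi_j(\beta,\varpi,a)\in\Gamma(\varpi^k)\qquad(1\le a\le J_j).
\]
When $c_j(\beta,\varpi)\ge J_j$, we choose them so that
$\beta+\xi_j(\beta,\varpi,a)\in S_j^*$ for every $a$. Otherwise the choice is arbitrary.

Make the following random choices, independently for $j_0<j\le\ell$. When $j\in A$, choose
an ordered pair $(\varpi_j,\pi_j)$ of distinct elements of $\cP_j$ uniformly. This is
possible because $R_j\ge2$. When $j\notin A$, choose $\pi_j\in\cP_j$ uniformly. For each
of the $J$ tuples $\bfa=(a_j)_{j\in A}$ with $1\le a_j\le J_j$, put
$\beta_\ell(\bfa)=\alpha$ and
\[
\beta_{j-1}(\bfa)=\begin{cases}
\bigl(\beta_j(\bfa)+\xi_j(\beta_j(\bfa),\varpi_j,a_j)\bigr)\pi_j^k,&\text{when $j\in A$},\\
\beta_j(\bfa)\pi_j^k,&\text{when $j\notin A$}.
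\end{cases}
\]
Let $X$ be the number of $\bfa$ with $\beta_{j_0}(\bfa)\in S_{j_0}$.

We first bound $\E X$ from below. The point $\beta_j(\bfa)$ depends only on the choices of
index exceeding $j$. Condition on these, and suppose that $\beta_j(\bfa)\in S_j$. If
$j\notin A$, then $\beta_{j-1}(\bfa)\in S_{j-1}$ with probability at least $\rho_j$. If
$j\in A$, then with probability at least $\rho_j/H$ one has
$c_j(\beta_j(\bfa),\varpi_j)\ge J_j$. In that event the perturbed point lies in $S_j^*$,
so at least $R_j-1\ge R_j/2$ elements of $\cP_j\setminus\{\varpi_j\}$ are good for it.
Thus $\beta_{j-1}(\bfa)\in S_{j-1}$ with probability at least $\rho_j^2/(2H)$. No index
with $R_j=1$ belongs to $A$, and so \eqref{2.2} yields
\[
\E X\gtrsim J\rho^2\prod_{\substack{j_0<j\le\ell\\ j\notin A}}\rho_j^{-1}
\gtrsim J\rho^2q^D .
\]
By \eqref{3.2}, it follows that
\begin{equation}\label{5.5}
\lambda^2\,\E X\gtrsim Jq^{D-2b}.
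\end{equation}

For an upper bound, condition on all of the $\varpi_j$, and put
\[
g_i=\prod_{j\in A_i}\varpi_j^k,\qquad m_i=\prod_{j\in I_i}\pi_j\qquad(1\le i\le r).
\]
Let $m_0$ be a product of further independent, uniformly chosen elements of
$\cP_1,\ldots,\cP_{j_0}$, so that $\varphi_0=F_{j_0}$. The sets $\cP_j$ are disjoint and
$\pi_j\ne\varpi_j$, so each $m_i$ is coprime to $g_1\cdots g_r$. By \eqref{2.2},
\eqref{5.1} and \eqref{5.2}, we are in the setting of \S4.

Given two tuples $\bfa$ and $\bfa'$, put $\delta_i=\beta_j(\bfa)-\beta_j(\bfa')$ with
$j=\max I_{i-1}$, for $1\le i\le r+1$. Then $\delta_{r+1}=0$ and
\[
\delta_i-\delta_{i+1}m_i^k\in\Gamma(g_i)\qquad(1\le i\le r).
\]
The last difference is a function of $m_i,\ldots,m_r$, since these polynomials determine
their factors $\pi_j$. Hence Lemma \ref{l4.2} applies to
$\delta_1=\beta_{j_0}(\bfa)-\beta_{j_0}(\bfa')$.

Moreover, if $\bfa\ne\bfa'$, then $\delta_1\ne0$. To see this, let $j$ be the largest
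index with $a_j\ne a_j'$. Then $\beta_j(\bfa)=\beta_j(\bfa')$, and so
$\beta_{j-1}(\bfa)-\beta_{j-1}(\bfa')$ is a non-zero element of $\Gamma(\varpi_j^k)$. All
subsequent multipliers, and the denominators of all subsequent perturbations, are coprime
to $\varpi_j$. Thus $\varpi_j\mid\den\delta_1$.

The points $\beta_{j_0}(\bfa)$ therefore form a set of $J$ elements in one coset of
$\Gamma(g_1\cdots g_r)$. We apply Lemma \ref{l4.3} to this set. Lemma \ref{l4.2} shows
that $\E\,\Xi\lesssim J^2q^{-4B}$, uniformly in the $\varpi_j$. By Cauchy's inequality,
\[
\lambda^2\,\E X\lesssim1+Jq^{-2B}=1+Jq^{-2b-2d}.
\]
Since $d$ is large and $D\ge0$, the last term is negligible in comparison with the right
hand side of \eqref{5.5}. This proves \eqref{5.4}.

\smallskip
{\it Conclusion.} By \eqref{5.3} and \eqref{5.4}, the product of all the $J_j$ is
$\lesssim q^{8kb+5k^2dr}$. Also $\rho^{-1}\lesssim q^b$ by \eqref{3.2}, and
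$\mu_0<8b+9d$. Lemma \ref{l3.2} now gives
\[
\mes S_\ell\lesssim q^{b+8kb+5k^2dr-k(n-\mu_0)}\le q^{(16k+1)b-kn+9kd+5k^2dr}.
\]
Finally, one has $9kd+5k^2dr\le E-d$, and the spare factor $q^{-d}$ absorbs the powers of
$d$ implicit in our notation.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.3}]
When $s\ge16k+1$, Theorem \ref{t5.1} shows that
\[
\int_\T|F(\alpha)|^s\,d\alpha\le q^{-sn}+\sum_{b=1}^nq^{-s(b-1)}
\mes\{\alpha:|F(\alpha)|\ge q^{-b}\}\ll nq^{E-kn}.
\]
The integral is unchanged when $\alpha$ is replaced by $\alpha z^k$. In \eqref{2.4} we
have $d=2M/\ell$ and $n\ge M-d$, so Minkowski's inequality yields
\[
\int_\T|\Phi(\alpha)|^s\,d\alpha\ll M^{\ell s+1}q^{(s-k)M+E+kd}.
\]
Here $E+kd\le12k^2M\ell^{-1}\log_2\ell$, which is at most $\varepsilon M/2$ when $\ell$ is
large enough.
\end{proof}

\section{An estimate on the minor arcs}
A single large value of $F$ produces many large values of a shorter sum. By Theorem
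\ref{t5.1} these must cluster, and this forces a rational approximation.

\begin{lemma}\label{l6.1}
Let $n$ be sufficiently large in terms of $q$, $k$ and $\ell$, and let
$E\le b\le n/(60k)$. If $|F(\alpha)|\ge q^{-b}$, then there are $a,g\in\F_q[t]$, with $g$
monic, such that
\[
\deg g\le21kb\qquad\text{and}\qquad|\alpha-a/g|<q^{21kb-kn}.
\]
\end{lemma}

\begin{proof}
Note that $n/\ell\le d\le b\le n/120$. Choose $j$ so that $\mu=d_{j+1}+\ldots+d_\ell$
satisfies $n/3\le\mu<n/3+d$, and put $n'=n-\mu$. Then $j\ge2$ and $20kb\le\mu\le n'$. By
Dirichlet's theorem we may write $\alpha=a/g+\beta$, where $g$ is monic, $(a,g)=1$,
$\deg g\le k\mu$ and $|g\beta|<q^{-k\mu}$. The standard divisor estimate shows that both
$k^{\omega(g)}$ and the number of divisors of $g$ are at most $q^{b/2}$.

The number $F(\alpha)$ is the average of $F_j(\alpha m^k)$ over the products
$m=\pi_{j+1}\cdots\pi_\ell$. Hence $\gtrsim q^{\mu-b}$ of these products satisfy
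$|F_j(\alpha m^k)|\ge q^{-b-1}$. At most $q^{\mu-3b/2}$ of them have $\deg(m,g)>2b$, and
we discard those. The function $F_j$ is constant on cosets of the ball
$|\theta|<q^{-kn'-1}$. By Theorem \ref{t5.1}, applied to $d_1,\ldots,d_j$, there are
$O(q^{(16k+2)b})$ cosets on which $|F_j|\ge q^{-b-1}$. As $16k+4\le18k$, we obtain a set
$\cM$ of at least $q^{\mu-18kb}$ remaining products $m$ for which the points $\alpha m^k$
lie in a single coset.

Fix $y\in\cM$, and for $m\in\cM$ put $\Delta=m^k-y^k$. Then
\[
\|\alpha\Delta\|<q^{-kn'}\le|g|^{-1}\qquad\text{and}\qquad|\beta\Delta|<|g|^{-1}.
\]
Thus $\|a\Delta/g\|<|g|^{-1}$, and it follows that
\begin{equation}\label{6.1}
g\mid\Delta\qquad\text{and}\qquad|\beta\Delta|<q^{-kn'}.
\end{equation}
Since $m$ and $y$ are monic of degree $\mu$ and $p\nmid k$, we have
$|\Delta|=q^{(k-1)\mu}|m-y|$. Some $m\in\cM$ satisfies $|m-y|\ge q^{\mu-18kb-1}$, and so
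$|\beta|<q^{18kb+1-kn}$.

It remains to bound $g$. Put $u=(y,g)$ and $g'=g/(g,u^k)$. As $y$ is squarefree, the
polynomial $y/u$ is coprime to $g$. By \eqref{6.1}, every $m\in\cM$ is divisible by $u$
and satisfies $(m/u)^k\equiv(y/u)^k\pmod{g'}$. Lemma \ref{l2.1} therefore gives
\[
q^{\mu-18kb}\le q^b\max\{q^\mu|g'|^{-1},1\}.
\]
Since $\mu-18kb>b$, we infer that $\deg g'\le(18k+1)b$. Finally $\deg u\le2b$, whence
$\deg g\le(20k+1)b$.
\end{proof}

We now fix a dissection of $\T$. Let $P$ be large, and put $M=P-1$ and
$Q=\lfloor P/3\rfloor$. Let $\mathfrak M$ be the union of the balls
\[
\{\alpha\in\T:|\alpha-a/g|<q^{Q-kP}\},
\]
with $g$ monic, $\deg a<\deg g\le Q$ and $(a,g)=1$. These are disjoint, because their
centres are at distance at least $q^{-2Q}$ from one another. Put
$\mathfrak m=\T\setminus\mathfrak M$.

\begin{theorem}\label{t6.2}
Let $\ell$ be sufficiently large in terms of $k$, and $P$ sufficiently large in terms of
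$q$, $k$ and $\ell$. Then
\[
\sup_{\alpha\in\mathfrak m}|\Phi(\alpha)|\le M^\ell q^{M-M/(100k)}.
\]
\end{theorem}

\begin{proof}
Put $b=M/(100k)$, and suppose that $|\Phi(\alpha)|>M^\ell q^{M-b}$. Then some term in
\eqref{2.4} has $|F_{\mathbf d}(\alpha z^k)|\ge q^{-b}$. Here $d=2M/\ell$ and $n\ge M-d$,
so that $E\le b\le n/(60k)$ when $\ell$ is large. Lemma \ref{l6.1} supplies an
approximation $a/g$ to $\alpha z^k$. Since $\deg z=M-n\le b$, we have
\[
\deg(gz^k)\le22kb\le Q\qquad\text{and}\qquad
\Bigl|\alpha-\frac a{gz^k}\Bigr|<q^{21kb-kM}\le q^{Q-kP}.
\]
On reducing the fraction to lowest terms, we see that $\alpha\in\mathfrak M$.
\end{proof}

\section{The proofs of Theorems \ref{t1.1} and \ref{t1.2}}
The major arcs are treated with $v=k+3$ unrestricted variables. Put
\[
f(\alpha)=\sum_{\deg x\le P}e(\alpha x^k).
\]
The analysis is of a standard kind (compare \cite{Kub,LW}). We include it because we need
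a lower bound that is uniform over all eligible polynomials. The following observation is
due in essence to Tornheim \cite{Tor}.

\begin{lemma}\label{l7.1}
The sums of $k$-th powers in a finite field form a subfield. Each of its elements has the
form $1+c_2^k+\ldots+c_v^k$.
\end{lemma}

\begin{proof}
The set in question is finite, contains $1$, and is closed under addition and
multiplication, so it is a subfield. The sets of sums of $j$ powers increase strictly with
$j$ until they fill this subfield. Each of them consists of $0$ together with some cosets
of the group of non-zero $k$-th powers, and there are at most $k$ such cosets. Hence $k$
summands suffice. Given an element $c$ of the subfield, we apply this conclusion to $c-1$.
\end{proof}

\begin{lemma}\label{l7.2}
When $P$ is large one has, uniformly for $N$ eligible for $P$,
\[
\int_{\mathfrak M}f(\alpha)^ve(-\alpha N)\,d\alpha\gg q^{(v-k)P}.
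\]
\end{lemma}

\begin{proof}
Write $S(g,a)=|g|^{-1}\sum_{x\bmod g}e(ax^k/g)$. If $|\beta|<q^{Q-kP}$, $\deg x\le P$ and
$\deg y<Q$, then $|\beta((x+y)^k-x^k)|\le q^{2Q-P-2}$, and so
$e(\beta(x+y)^k)=e(\beta x^k)$. Averaging over $y$, we find that
$f(a/g+\beta)=S(g,a)f(\beta)$ whenever $\deg g\le Q$. The integral is therefore equal to
\[
\mathfrak J\sum_{\deg g\le Q}\mathfrak A(g),\qquad\text{where}\qquad
\mathfrak A(g)=\sum_{\substack{a\bmod g\\ (a,g)=1}}S(g,a)^ve(-aN/g)
\]
and, by \eqref{2.1},
\[
\mathfrak J=q^{Q-kP}\card\{\mathbf x:\deg x_i\le P,\
\deg(x_1^k+\ldots+x_v^k-N)<kP-Q\}.
\]

By Lemma \ref{l7.1}, we may choose the coefficients of $t^P$ in $x_1,\ldots,x_v$, the
first being $1$, so as to match the coefficient of $t^{kP}$ in $N$. Choose the other
coefficients of $x_2,\ldots,x_v$ freely. As $p\nmid k$, the remaining $Q$ conditions
determine the next $Q$ coefficients of $x_1$ in turn, and leave its last $P-Q$
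coefficients free. Hence $\mathfrak J\ge q^{(v-k)P}$.

We turn to the series, and suppose that $\varpi\nmid a$. The classical estimate for Gauss
sums gives $|S(\varpi,a)|\le k|\varpi|^{-1/2}$. When $h\ge2$, the substitution
$x\mapsto x+\varpi^{h-1}y$ shows that the units contribute nothing to $S(\varpi^h,a)$.
Consequently
\[
S(\varpi^h,a)=|\varpi|^{-1}\quad(2\le h\le k),\qquad
S(\varpi^h,a)=|\varpi|^{-1}S(\varpi^{h-k},a)\quad(h>k).
\]
The multiplicative function $\mathfrak A$ is majorised by the multiplicative function
$\mathfrak A^*(g)=\sum_{(a,g)=1}|S(g,a)|^v$, which does not depend on $N$. Since
$v=k+3\ge5$, we have
\[
\sum_{h\ge1}\mathfrak A^*(\varpi^h)\ll\bigl(|\varpi|^{1-v/2}+|\varpi|^{k-v}\bigr)
\sum_{j\ge0}|\varpi|^{(k-v)j}\ll|\varpi|^{-3/2}.
\]
Thus $\sum_g\mathfrak A(g)$ converges absolutely and uniformly in $N$. Its value is
$\prod_\varpi\chi_\varpi$, where $\chi_\varpi=1+O(|\varpi|^{-3/2})$, and by \eqref{2.1},
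\[
\chi_\varpi=\lim_{h\to\infty}|\varpi|^{h(1-v)}
\card\{\mathbf x\bmod\varpi^h:x_1^k+\ldots+x_v^k\equiv N\ (\mathrm{mod}\ \varpi^h)\}.
\]
Lemma \ref{l7.1} provides a solution modulo $\varpi$ with $x_1=1$, and Hensel's lemma then
gives $\chi_\varpi\ge|\varpi|^{1-v}$. The product is therefore bounded below by a positive
number depending only on $q$ and $k$. By uniform convergence, the same is true of the
truncated series, which is real, once $P$ is large.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.2}]
Fix $\ell$ so large that Theorem \ref{t6.2} applies, and that Theorem \ref{t1.3} applies
with $\varepsilon=1/(200k)$. Put $u=s-v$, so that $u\ge16k+2$. The number of solutions to
be estimated is at least
\[
\int_\T f(\alpha)^v\Phi(\alpha)^ue(-\alpha N)\,d\alpha .
\]
We bound $f$ trivially on the minor arcs. Their contribution is then
\[
\ll q^{vP}\Bigl(\sup_{\mathfrak m}|\Phi|\Bigr)^{u-16k-1}\int_\T|\Phi(\alpha)|^{16k+1}
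\,d\alpha\ll P^{\ell u}q^{(s-k)P-P/(200k)}.
\]
The contribution of the major arcs is
\[
\sum_{y_1,\ldots,y_u\in\cA_\ell(M)}\int_{\mathfrak M}f(\alpha)^v
e\bigl(-\alpha(N-y_1^k-\ldots-y_u^k)\bigr)\,d\alpha .
\]
Each $y_i$ has degree $P-1$, so subtracting $y_i^k$ leaves the coefficient of $t^{kP}$
unchanged. By Lemma \ref{l7.1}, it also preserves the conditions modulo each irreducible.
Hence $N-y_1^k-\ldots-y_u^k$ is eligible for $P$. By Lemma \ref{l7.2} and \eqref{2.5}, the
major arcs contribute $\gg q^{(s-k)P}$, and the theorem follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.1}]
A sum of $k$-th powers $N$ is eligible for $P(N)$, so the upper bound is immediate from
Theorem \ref{t1.2}.

For the lower bound, let $W$ be the product of the monic irreducibles $\varpi$ with
$|\varpi|<k^2$. When $|\varpi|\ge k^2$, the subfield of sums of $k$-th powers modulo
$\varpi$ has at least $1+(|\varpi|-1)/k>|\varpi|^{1/2}$ elements, and so is the whole
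field. Every multiple $N$ of $W$ of degree $kP-1$ is therefore eligible for $P$, and has
$P(N)=P$. For large $P$ there are $\gg q^{kP}$ such polynomials, and by Theorem \ref{t1.2}
all are sums of $k$-th powers. At most $q^{s(P+1)}$ of them have a strict representation
with $s$ summands. Letting $P\to\infty$, we conclude that $G_q(k)\ge k$.
\end{proof}

\end{document}
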